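\documentclass[oneside]{amsart}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{problem*}{Problem}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}

\begin{document}

\title[The generalized LCDC and log-subharmonic densities]{The generalized Log-Convex Density Conjecture and log-subharmonic densities in warped products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in a warped product with a nondecreasing log-subharmonic radial density and fibers of nondecreasing area, the fibers minimize surface area as soon as they are all stable. The fiber may be a sphere or, with the corresponding condition, any closed manifold with at least the spherical isoperimetric profile. This relaxes Howe's convexity hypothesis to the stability threshold. It contains the log-convex isoperimetric inequalities in Euclidean and hyperbolic space and the sharp inequality for two power densities. Without density, it characterizes the rotationally symmetric metrics with nondecreasing warp factor in which centered balls are isoperimetric. We also show that the generalized Log-Convex Density Conjecture, which predicts that stability alone suffices, is false in every dimension, even for densities arbitrarily close to log-subharmonic.
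\end{abstract}

\maketitle

\emph{MSC Classification: 53A10, 49Q20. Key words: Manifolds with density, Log-Convex Density Conjecture, isoperimetric, warped product, stable spheres, log-subharmonic density.}

\tableofcontents

\section{Introduction}

Our subject is a local-to-global question about manifolds with density:

\begin{problem*}
Suppose that every vertical fiber of a warped product with radial density is stable. Must the fibers have least surface area for the volume they bound?
\end{problem*}

A \emph{region} is a set $E$ of locally finite perimeter, taken up to null sets. Its volume $|E|$ and surface area $|\partial E|$ are weighted by positive functions $\Psi_V$ and $\Psi_S$, and the density is \emph{simple} if these agree. A region is \emph{isoperimetric} if it has least surface area for its volume. A hypersurface is \emph{stable} if it is critical, with nonnegative second variation, under volume-preserving deformations.

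In $\R^n$ with smooth simple radial density, the spheres about the origin are stable exactly when the density is log-convex \cite{RCBM}. Chambers \cite{Ch} proved Brakke's conjecture that they are then isoperimetric. The following extension goes back to Morgan \cite{Mo}; we take the formulation from \cite[Sec.~1]{DHKPZ}.

\begin{conjecture}[Generalized Log-Convex Density Conjecture]\label{conj}
In $\R^n$ with smooth radial surface and volume densities, if the spheres about the origin are stable, then they are isoperimetric.
\end{conjecture}

Howe \cite[Thm.~2.8]{Howe} gave a general criterion in warped products: under conditions at the ends, fibers are isoperimetric if their area is a convex function of the volume they bound. Convexity is much stronger than stability, and it fails in Euclidean space itself. The stability threshold has since been reached for particular densities. Silini \cite{Si} treated strictly log-convex densities on hyperbolic space. The conjecture of Alvino \emph{et al.} \cite{ABCMP} on two power densities was proved by Fan, Li and Zhang \cite{FLZ} for $n\ge3$, and by McGillivray for $n=2$ (see \cite[Sec.~1.1]{FLZ}).

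We reach the threshold for the following class of spaces.

\begin{defn}\label{def}
Let $m=n-1\ge1$. Let $L$ be a closed Riemannian $m$-manifold whose isoperimetric profile is at least that of the unit sphere $\Sph^m$, both measures being normalized to total mass $1$. Let $Z=(r_-,r_+)$ be an interval, possibly infinite, and let $g$ and $\Psi=e^\phi$ be positive $C^2$ functions on $Z$. Give $Z\times_gL$ the metric $dr^2+g^2dl^2$ and the simple density $\Psi$. Put
\[
B_r=(r_-,r)\times L,\qquad A=\Psi g^m,\qquad S=g^2(\log A)''+m,
\]
so that $A(r)=|\partial B_r|$. We call the space \emph{admissible} if
\[
A'\ge0,\qquad \phi'\ge0,\qquad \Delta\phi=\phi''+m\frac{g'}{g}\phi'\ge0,\qquad S\ge0 .
\]
\end{defn}

By the L\'evy--Gromov inequality, $L$ may be any closed connected manifold with $\mathrm{Ric}\ge m-1>0$. Any closed connected manifold qualifies after rescaling. The second variation of a fiber is a positive multiple of $\int_L(|\nabla u|^2+(S-m)u^2)$, so for $L=\Sph^m$ the condition $S\ge0$ is exactly stability. Howe's convexity condition is $S\ge m$.

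Our main result, Theorem \ref{thm:main}, is that the fibers of an admissible space minimize surface area. It contains the inequalities of Chambers, Silini, McGillivray and Fan--Li--Zhang (Example \ref{ex}), and its proof uses none of them. Corollary \ref{cor} weakens Howe's condition with no subharmonicity assumption. Theorem \ref{thm:pole} shows that in a complete rotationally symmetric manifold with $g'\ge0$ and no density, centered balls are isoperimetric if and only if $g'^2-gg''\le1$.

Some hypothesis beyond stability is needed: Theorem \ref{thm:false} disproves Conjecture \ref{conj} for every $n\ge2$. It also shows that $\Delta\phi\ge0$ cannot be weakened to $\Delta\phi\ge-\delta|\nabla\phi|$ for any $\delta>0$, nor to $\Delta\Psi\ge0$.

For general warp factors, the closest earlier result is that of Guan, Li and Wang \cite{GLW}. With no density, they prove that fibers minimize among \emph{graphs} over $L$ when $0\le g'^2-gg''\le1$ and $\mathrm{Ric}_L\ge m-1$. When $g'\ge0$ we remove both the graph assumption and the lower bound. The necessity of the upper bound is known \cite{LW,Ba}. Brendle \cite{Br} and, with density, Bai and Xia \cite{BX} classify constant mean curvature hypersurfaces under conditions involving third derivatives of the data. Aryan and Silini \cite{AS} showed that stability does not imply minimality in a related problem with a potential energy.

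Like Chambers, we symmetrize and study a generating curve. Comparison with other densities appears in \cite{BM,Howe}. Multipliers depending on the slope are used for radial graphs in \cite{FLZ}, in a role similar to that of our function $h$ below. The main new idea is to minimize over the ambient space and the region simultaneously. This forces $S$ to vanish wherever it could enter the curve equation with the wrong sign.

Section \ref{sec:wp} proves the main theorem. Section \ref{sec:Rn} applies it to $\R^n$ and constructs the counterexamples.

\section{Minimization of surface area in warped products}\label{sec:wp}

Define $t$ by $dt=dr/g$. Surface area and volume in $Z\times_gL$ are those of the product metric $dt^2+dl^2$ with surface density $A$ and volume density $Ag$. Set
\[
a=(\log A)_t,\qquad \gamma=(\log g)_t,\qquad \mu=\phi_t,\qquad Q=g^2\Delta\phi .
\]
Then
\begin{equation}\label{eq:SQ}
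a=m\gamma+\mu,\qquad S=a_t-a\gamma+m,\qquad Q=\mu_t+(m-1)\gamma\mu .
\end{equation}

We use the following standard form of symmetrization; see \cite{Ros,MHH}, and \cite{CPS} for $L=\Sph^m$.

\begin{prop}\label{prop:sym}
Let $E\subset\R\times L$ be a region whose slice at $t$ has measure $\alpha(t)$. Let $E^*\subset\R\times\Sph^m$ be the region whose slice at $t$ is the cap of measure $\alpha(t)$ about a fixed pole. For every positive continuous surface density $A(t)$,
\[
|\partial E|\ge|\partial E^*|=\int A\sqrt{|D\alpha|^2+I(\alpha)^2\,dt^2},
\]
where $I$ is the normalized isoperimetric profile of $\Sph^m$.
\end{prop}

Until the end of Lemma \ref{lem:main}, we take $L=\Sph^m$ and restrict an admissible space to a compact interval on which $a>0$. There we use the coordinate $x=\log A\in[x_-,x_+]$, and we fix $x_0\in(x_-,x_+)$. Regard $\mu$ and $a$ as functions of $x$, and rename the latter $a_0$. Since $d/dt=a\,d/dx$,
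\[
2S=(a^2)_x-\Xi(x,a^2),\qquad\text{where}\quad \Xi(x,b)=\tfrac2m\big(b-\mu(x)\sqrt b\big)-2m .
\]

\begin{defn}
Let $\mathcal C$ be the set of bounded measurable functions $a\ge a_0$ on $[x_-,x_+]$ with $a(x_+)=a_0(x_+)$ for which $a(x)^2-\int_{x_-}^x\Xi(y,a(y)^2)\,dy$ is nondecreasing. For $a\in\mathcal C$, the \emph{model space} $M_a$ is defined by
\begin{equation}\label{eq:model}
dt=\frac{dx}{a},\qquad A=e^x,\qquad \log\frac{g(x)}{g(x_0)}=\frac1m\int_{x_0}^x\Big(1-\frac{\mu}{a}\Big),
\end{equation}
with $\mu(x)$ and $g(x_0)$ the same for all $a$.

Let $B=\{x<x_0\}$. A \emph{competitor} is a region $E\subset\R\times\Sph^m$ with $\{x<x_-\}\subset E\subset\{x\le x_+\}$. Write $P$ for its surface area in $M_a$ and $N=|E\setminus B|-|B\setminus E|$ for its net volume. A \emph{minimizing pair} $(a,E)$ minimizes $P$ over all $a\in\mathcal C$ and all competitors with $N=0$.
\end{defn}

We record three properties of $\mathcal C$.

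(C1) In $M_a$ the function $a$ has bounded variation, \eqref{eq:SQ} holds, and $S$ is a nonnegative measure. Moreover $Q\ge0$, because $Q/a=\mu_x+\frac{m-1}m(1-\mu/a)\mu$ is nondecreasing in $a$ and $a\ge a_0$. In particular $g^{m-1}\mu$ is nondecreasing.

(C2) Since $\mu\ge0$, the function $\Xi$ is convex in $b$. Hence $\{a^2:a\in\mathcal C\}$ is convex.

(C3) Given $a\in\mathcal C$ and $z\in(x_-,x_+]$, solve $b_x=\Xi(x,b)$ backward from $b(z)=a(z-)^2$. By Gronwall's inequality and the linear growth of $\Xi$, the solution exists on $[x_-,z]$, and $b\ge a^2$ on $[x_-,z)$. Taking $z=x_+$ bounds $\mathcal C$ uniformly. So $a^2+Cx$ is nondecreasing for a uniform $C$, and $\mathcal C$ is sequentially compact under pointwise convergence by Helly's theorem.

\begin{lem}\label{lem:exist}
A minimizing pair exists. If $(a,E)$ is minimizing, then so is $(a,E^*)$, and $\partial E^*$ is a compact $C^1$ hypersurface of revolution.
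\end{lem}

\begin{proof}
Take a minimizing sequence. By (C3) we may assume that $a_j\to a\in\mathcal C$. Normalize $t(x_-)=0$. Then the numbers $t(x_+)$ converge, and $A_j$ and $g_j$, extended by constants, converge uniformly as functions of $t$. Compactness and lower semicontinuity of perimeter give a minimizing pair. By Proposition \ref{prop:sym}, $(a,E^*)$ is also minimizing.

Now let $E=E^*$, and use the Euclidean coordinates $e^t\omega$, $\omega\in\Sph^m$. Suppose that $F$ differs from $E$ only inside a small ball of radius $\rho$. Replacing $F$ by $(F\cup\{x<x_-\})\cap\{x\le x_+\}$ costs $O(\rho^n)$ in perimeter, by the divergence theorem for the unit radial field. Restoring $N=0$ by a deformation away from the ball also costs $O(\rho^n)$. As $A$ is Lipschitz, the Euclidean perimeter of $E$ in the ball exceeds that of $F$ by at most $C\rho^n$.

For such almost minimizers, Tamanini \cite{Ta} proves the following. Tangent cones are area minimizing, the boundary is $C^1$ near any point where a tangent cone is a half-space, and the remaining singular set has dimension at most $n-8$ (it is empty if $n<8$). A singular point off the axis would have an orbit of dimension $n-2$, which is impossible. At a point of the axis, the link of a tangent cone is a union of parallels, each of them minimal. It is therefore the equator, and the point is regular.
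\end{proof}

Suppose now that $(a,E)$ is minimizing and $E=E^*\ne B$. Let $\theta\in[0,\pi]$ be the distance from the pole of $\Sph^m$. The outermost point of $\partial E$ on the axis $\theta=0$ is the highest point of $\partial E$, and it has $x>x_0$ because $N=0$. Starting there, parametrize the generating curve of its component by arclength $s$ in the $(t,\theta)$-plane:
\[
\dot t=-\sin\sigma,\qquad\dot\theta=\cos\sigma .
\]
The angle $\sigma$ is continuous and starts at $0$. It stays in $[0,\pi]$ because the slices are caps. The curve ends on the axis with $\sigma\in\{0,\pi\}$.

If $\sigma\equiv0$, the component is a fiber of area greater than $e^{x_0}=|\partial B|$, contradicting minimality. So there is a maximal interval $(s_0,s_1)$ on which $0<\sigma<\pi$, and we can choose it so that
\[
\sigma(s_0)=0,\qquad x(s_0)>x_0 .
\]
We call it \emph{the arc}. Between the levels $x(s_1)$ and $x(s_0)$, the arc generates all of $\partial E$. Along it, put
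\[
k=\cot\theta\sin\sigma,\qquad D=\dot\sigma-k,\qquad\Phi(\theta)=\int_0^\theta\sin^{m-1}\vartheta\,d\vartheta .
\]
Thus $D$ is the difference of the principal curvatures in the product metric. In integral formulas we omit the common factor $1/\Phi(\pi)$.

\begin{lem}\label{lem:EL}
There is a constant $\lambda>0$ such that, along the arc,
\begin{equation}\label{eq:EL}
\dot\sigma+(m-1)k+a\cos\sigma=\lambda g,\qquad\text{that is,}\qquad D=\lambda g-a\cos\sigma-mk .
\end{equation}
Moreover:
\begin{enumerate}
\item $D(s_0+)\ge0$, and if $\sigma(s_1)=0$ then $D(s_1-)\le0$.
\item If $\sigma(s_1)=\pi$, then $\theta(s_1)=0$ and $D(s_1-)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
The arc is a $C^1$ graph $\theta(t)$ with $x_-<x<x_+$. For some multiplier $\lambda$ it is critical for
\[
\int\Big(A\sin^{m-1}\theta\sqrt{1+\theta_t^2}-\lambda Ag\,\Phi(\theta)\Big)dt .
\]
The Euler--Lagrange equation shows that $\sigma$ is locally Lipschitz and gives \eqref{eq:EL}. The one-sided derivatives of $\sigma$ are given by the one-sided values of $a$.

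Volume can be restored on any piece of the arc at marginal cost $\lambda$. Hence every one-sided variation of $(a,E)$ through model spaces and competitors that leaves some piece of the arc fixed satisfies
\begin{equation}\label{eq:FV}
\delta P\ge\lambda\,\delta N .
\end{equation}

By \eqref{eq:EL},
\[
\frac d{ds}\big(\sin^{m-1}\theta\sin\sigma\big)=(\lambda g-a\cos\sigma)\sin^{m-1}\theta\;\dot\theta .
\]
Integrating from an endpoint on the axis shows that $mk$ and $\lambda g-a\cos\sigma$ have the same limit there, so $D\to0$. At an endpoint off the axis, $k\to0$, so $D$ and $\dot\sigma$ have the same limit. Since $\sigma>0$ on the arc, this proves (1). At $s_0$, the limit of $\lambda g-a$ is that of $mk\ge0$ in the first case and that of $\dot\sigma$ in the second. It is nonnegative in both, so $\lambda>0$.

For (2), suppose that $\sigma(s_1)=\pi$ and $\theta_1=\theta(s_1)>0$. As $\theta$ decreases near $s_1$, we have $\theta_1<\pi$. Locally $E=\{t>u(\theta)\}$ with $u\in C^1$, $u'\ge0$ and $u'(\theta_1)=0$. This graph lies strictly above $x=x_-$, because $E\supset\{x<x_-\}$. So we may replace $u$ by $u-\epsilon\zeta$, with $\zeta\ge0$ supported near $\theta_1$. Since $A$ is increasing, \eqref{eq:FV} gives
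\[
-\int Y\zeta'\,d\theta\ge\lambda\int Ag\sin^{m-1}\theta\;\zeta\,d\theta,\qquad Y=\frac{A(u)\sin^{m-1}\theta\;u'}{\sqrt{1+u'^2}} .
\]
Thus $Y$ is strictly increasing near $\theta_1$. This contradicts $Y\ge0$ and $Y(\theta_1)=0$. So the arc ends on the axis, where $D\to0$.
\end{proof}

The next lemma uses minimality with respect to the space.

\begin{lem}\label{lem:space}
The measure $S$ vanishes on the open part of the arc where
\[
G:=\sin^{m-1}\theta\sin\sigma-\lambda g\,\Phi(\theta)>0 .
\]
\end{lem}

\begin{proof}
Suppose that $G>0$ for $x\in[y,z]$ and that $S\neq0$ on $(y,z)$. Take $b$ as in (C3), and let $\hat a=\sqrt b$ on $(y,z)$ and $\hat a=a$ elsewhere. Then $\hat a\in\mathcal C$ and $\hat a\ge a$, with strict inequality on a set of positive measure. By (C2), the formula $a_\epsilon^2=a^2+\epsilon(\hat a^2-a^2)$ defines a path in $\mathcal C$. Let
\[
\eta=-\frac{d}{d\epsilon}\Big|_{\epsilon=0}\frac1{a_\epsilon}\ \ge0 .
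\]
Keep $E$ fixed in the coordinates $(x,\theta)$, and let $\theta(x)$ be the radius of its slice at $x$. The only part of $P$ that changes is $\int_y^ze^x\sin^{m-1}\theta\sqrt{a^{-2}+\theta_x^2}\,dx$. Hence
\[
\delta P=-\int e^x\sin^{m-1}\theta\sin\sigma\;\eta\,dx .
\]
The net volume is
\[
N=\int\frac{e^xg}{a}\big[\Phi(\theta)-\Phi(\pi)\mathbf 1_{x<x_0}\big]\,dx .
\]
By \eqref{eq:model}, $\delta\log g(x)=\frac1m\int_{x_0}^x\mu\eta$. Both this quantity and the bracket are nonnegative for $x>x_0$ and nonpositive for $x<x_0$. So the change in $g$ does not decrease $N$, and
\[
\delta N\ge-\int e^xg\,\Phi(\theta)\,\eta\,dx .
\]
Therefore $\delta P-\lambda\,\delta N\le-\int e^xG\eta\,dx<0$, contradicting \eqref{eq:FV}.
\end{proof}

\begin{lem}\label{lem:main}
If $\mu(x_0)>0$, then every minimizing pair has $E=B$. In particular, in every $M_a$ each competitor with $N=0$ has $P\ge e^{x_0}$.
\end{lem}

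\begin{proof}
If $E\ne B$ then $E^*\ne B$, so it suffices to show that the arc cannot exist. We first derive two identities. They hold as measures on the arc, with $S\sin\sigma\,ds$ denoting the measure $S$ carried over from the $t$-axis. The only factor in them that can jump is $a$, so the product rule applies.

From $\dot\sigma=D+k$ we get $\dot k=D\cot\theta\cos\sigma-\sin\sigma\cos\sigma$. Differentiating \eqref{eq:EL} gives
\[
\dot D=-\gamma\lambda g\sin\sigma+a_t\sin\sigma\cos\sigma+a(D+k)\sin\sigma-m\dot k .
\]
Let $W=(A/g)\sin^m\theta$, so that $\dot W/W=m\cot\theta\cos\sigma-(a-\gamma)\sin\sigma$. Substituting $\lambda g=D+a\cos\sigma+mk$ and using \eqref{eq:SQ}, we obtain
\begin{equation}\label{eq:WD}
\frac d{ds}(WD)=W\sin\sigma\,(S\cos\sigma+\mu k).
\end{equation}

To remove the term containing $k$, define
\[
h(\sigma)=\frac1{\sin^m\sigma}\int_0^\sigma\sin^{m+1}\tau\,d\tau,\qquad\text{so that}\qquad h'+mh\cot\sigma=\sin\sigma .
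\]
On $[0,\pi/2]$ we have $0\le h'\le\sin\sigma$. Since $\cot\theta\cos\sigma=k\cot\sigma$ and $\mu_t+(a-\gamma)\mu=Q+\mu^2$,
\[
\frac d{ds}(W\mu h)=W\big(\mu k\sin\sigma+\mu h'D-(Q+\mu^2)h\sin\sigma\big).
\]
Subtracting this from \eqref{eq:WD}, we find that $U=W(D-\mu h)$ satisfies
\begin{equation}\label{eq:U}
\dot U+\mu h'U=W\big(S\sin\sigma\cos\sigma+Qh\sin\sigma+m\mu^2h^2\cot\sigma\big).
\end{equation}

\emph{Step 1: the arc reaches $\sigma=\pi/2$ with $D>0$.} While $\sigma<\pi/2$, the right side of \eqref{eq:U} is nonnegative. It is positive near $s_0$, because $\mu>0$ for $x\ge x_0$ by (C1). Also $U(s_0+)\ge0$ by Lemma \ref{lem:EL}. So $U\exp\int_{s_0}^s\mu h'$ is positive and nondecreasing while $\sigma<\pi/2$.

If $\sigma<\pi/2$ on the whole arc, then $\sigma(s_1)=0$, and Lemma \ref{lem:EL} gives $U(s_1-)\le0$, a contradiction. Hence there is a first $s_2\in(s_0,s_1)$ with $\sigma(s_2)=\pi/2$. There $\cos\sigma=0$, so $D$ is continuous at $s_2$, and $D(s_2)>0$.

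\emph{Step 2: $D$ stays positive.} Let
\[
K=\{s\in[s_2,s_1):G\le0\ \text{ or }\ \theta\ge\pi/2\},
\]
a relatively closed set. We claim that $\lambda g>mk$ on $K$. This is clear if $\theta\ge\pi/2$. If $\theta<\pi/2$, then $m\Phi(\theta)\cos\theta<\sin^m\theta$, and $G\le0$ gives
\[
\lambda g\ge\frac{\sin^{m-1}\theta\sin\sigma}{\Phi(\theta)}>mk .
\]
Thus both one-sided values of $D$ satisfy
\begin{equation}\label{eq:K}
D>a\,|\cos\sigma|\qquad\text{at points of $K$ where }\sigma\ge\pi/2 .
\end{equation}
Off $K$ we have $k>0$, and $S=0$ by Lemma \ref{lem:space}. So by \eqref{eq:WD}, $WD$ is nondecreasing on each interval of $(s_2,s_1)\setminus K$. The left endpoint of such an interval is $s_2$ or a point of $K$. It follows that $D>0$ from $s_2$ on, for as long as $\sigma\ge\pi/2$.

During this time the one-sided derivatives of $\sigma$ are positive. Indeed $\dot\sigma=D+k>0$ if $k\ge0$, and $\dot\sigma\ge\lambda g$ by \eqref{eq:EL} if $k<0$. Hence $\sigma$ increases and $D>0$ on all of $[s_2,s_1)$. In particular $\sigma(s_1)=\pi$.

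\emph{Step 3: the arc cannot end.} By Lemma \ref{lem:EL}, $D\to0$ at $s_1$. As $a\ge\min a_0>0$, inequality \eqref{eq:K} shows that $K$ does not accumulate at $s_1$. So $WD$ is positive and nondecreasing near $s_1$, and yet it tends to $0$. This is the required contradiction.
\end{proof}

We now return to general admissible spaces.

\begin{thm}\label{thm:main}
Let $Z\times_gL$ be admissible and let $r_0\in Z$.
\begin{enumerate}
\item If $E$ agrees with $B_{r_0}$ outside a compact set and $|E\setminus B_{r_0}|=|B_{r_0}\setminus E|$, then $|\partial E|\ge|\partial B_{r_0}|$.
\item If the total volume is infinite, $|B_{r_0}|<\infty$, and $A\to0$ at $r_-$, then $B_{r_0}$ is isoperimetric.
\item If the total volume $V_0$ is finite, $A\to0$ at $r_-$, $\int_{r_0}^{r_+}\Psi g^{n-2}dr=\infty$, and $|B_{r_0}|\le V_0/2$, then $B_{r_0}$ is isoperimetric.
\end{enumerate}
If moreover $A'>0$ on $Z$ and $S(r_0)>0$, then in each case $B_{r_0}$ is the only minimizer, apart from its complement when $|B_{r_0}|=V_0/2$ in (3).
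\end{thm}

\begin{proof}
By Proposition \ref{prop:sym} we may take $L=\Sph^m$. Let $\alpha(r)$ be the measure of the slice of $E$ at $r$.

(1): Restrict to a compact interval outside which $E$ agrees with $B_{r_0}$. Replace $\phi$ by $\phi+\epsilon e^{pt}$, where $p>m\max|\gamma|$. With $f=\epsilon pe^{pt}>0$, this adds $f$ to both $a$ and $\mu$, adds $(p-\gamma)f$ to $S$, and adds $(p+(m-1)\gamma)f$ to $Q$. The new space is admissible, with $a>0$ and $\mu>0$. In it $E$ has net volume zero with respect to some $B_{r_\epsilon}$, and $r_\epsilon\to r_0$ as $\epsilon\to0$. Apply Lemma \ref{lem:main} and let $\epsilon\to0$.

(2) and (3): Let $|E|=|B_{r_0}|$ and $|\partial E|<\infty$. Since $\int A|D\alpha|\le|\partial E|$ and $A$ is nondecreasing, $\alpha$ has a limit at $r_+$. Suppose first that this limit is $0$, as it must be in (2). Then
\[
A(r)\alpha(r)\le\int_r^{r_+}A|D\alpha|\longrightarrow0\qquad\text{as }r\to r_+ .
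\]
For almost all $r'<r''$, the region $(E\cup B_{r'})\cap B_{r''}$ has surface area at most $|\partial E|+A(r')+A(r'')\alpha(r'')$. Its volume tends to $|E|$ as $r'\to r_-$ and $r''\to r_+$. Applying (1) and passing to the limit gives $|\partial E|\ge A(r_0)$. This argument does not use the bound $|B_{r_0}|\le V_0/2$.

In (3), we have $\int\Psi g^{n-2}I(\alpha)\,dr\le|\partial E|$, so the limit of $\alpha$ is $0$ or $1$. If it is $1$, apply the preceding argument to the complement of $E$. The complement has the volume of some $B_{r_1}$ with $r_1\ge r_0$, so $|\partial E|\ge A(r_1)\ge A(r_0)$.

Uniqueness: Suppose that $|\partial E|=A(r_0)$. Passing to the complement if necessary in (3), we may assume that $\alpha\to0$ at $r_+$. Use the coordinate $x=\log A$, and choose $J=(x_0-\delta,x_0)$ with $S>0$ on $\bar J$. Add to $a$ a small smooth function that is positive exactly on $J$, and define a new space by \eqref{eq:model}. It is admissible, by the formula for $Q/a$ in (C1), and it satisfies the same conditions at the ends.

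This change does nothing for $x>x_0$, and it does not increase $1/a$ or $g$. So $|\partial E|$ does not increase, and $|B_{r_0}\setminus E|$ decreases strictly unless $\alpha=1$ almost everywhere on $J$. If it decreased, the inequality already proved, applied in the new space, would give $|\partial E|>A(r_0)$. So $\alpha=1$ on $J$. Now $\int A|D\alpha|\le A(r_0)$, and $A$ is strictly increasing. This forces $\alpha=\mathbf 1_{r<r_0}$.
\end{proof}

\begin{rem*}
Statement (1) extends to spaces with a neck. Suppose that $A$ is nonincreasing for $r\le r_*$ and that the space is admissible for $r\ge r_*$. Then (1) holds for $r_0\ge r_*$, because replacing $E$ by $E\cup B_{r_*}$ neither increases its surface area nor decreases its net volume.
\end{rem*}

Comparison gives a criterion with no monotonicity or subharmonicity assumption on $\Psi$.

\begin{cor}\label{cor}
Let $L$, $g$ and $\Psi$ be as in Definition \ref{def}, and let $\Psi_0=\inf\Psi\ge0$. Suppose only that $A'\ge0$ and
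\[
A^{2/m}(\log A)''\ge-m\,\Psi_0^{2/m}.
\]
Then statements (1)--(3) of Theorem \ref{thm:main} hold.
\end{cor}

\begin{proof}
Statements (2) and (3) were deduced from (1) using only $A'\ge0$. For (1) we may restrict to a compact interval, and so assume that $\Psi_0>0$. The space with warp factor $(A/\Psi_0)^{1/m}\ge g$ and constant density $\Psi_0$ is admissible. It has the same volumes and fiber areas as the given space, and no larger surface areas.
\end{proof}

If the area of a fiber is written as a function $F$ of the volume it bounds, then $(\log A)''=FF''$. So Howe's hypothesis, for $C^2$ data and closed fibers, is the case of Corollary \ref{cor} in which the right side is replaced by $0$.

\section{$\R^n$ with radial density}\label{sec:Rn}

Let $\rho$ be the Euclidean radius. The space $\R^n-\{0\}$ with radial densities $\Psi_S$ and $\Psi_V$ has the same surface areas and volumes as the warped product with fiber $\Sph^m$ and
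\[
t=\log\rho,\qquad g=\rho\,\Psi_V/\Psi_S,\qquad\Psi=\Psi_S^n/\Psi_V^{n-1},\qquad A=\rho^{n-1}\Psi_S
\]
(see \cite[Prop.~2.1]{Howe}). Below, $\Delta$ and $\nabla$ always refer to this warped metric. We obtain a corrected form of Conjecture \ref{conj}.

\begin{thm}\label{thm:Rn}
Give $\R^n-\{0\}$ radial $C^2$ densities with finite volume at the origin and infinite total volume. Suppose that $\rho^{n-1}\Psi_S$ is nondecreasing and tends to $0$ at the origin, and that
\[
\rho^{n-1}\Big(\frac{\Psi_V}{\Psi_S}\Big)^{n-2}\frac d{d\rho}\log\frac{\Psi_S^n}{\Psi_V^{n-1}}
\]
is nonnegative and nondecreasing. Then balls about the origin are isoperimetric for all volumes if and only if all spheres about the origin are stable, that is,
\[
\frac d{d\rho}\left(\frac{\frac d{d\rho}(\rho^{n-1}\Psi_S)}{\rho^{n-1}\Psi_V}\right)+\frac{(n-1)\Psi_S}{\rho^2\Psi_V}\ge0 .
\]
\end{thm}

\begin{proof}
The first displayed quantity is $g^m\phi'$, and the second is $S/(\rho g)$. Stability is necessary for minimality, and it is sufficient by Theorem \ref{thm:main}(2).
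\end{proof}

When the origin is a smooth point, we can also prove uniqueness at neutrally stable spheres.

\begin{thm}\label{thm:pole}
Give $\R^n$ a smooth complete metric $dr^2+g(r)^2d\omega^2$ with $g'\ge0$, and a smooth radial density $e^\phi$ with $\Delta\phi\ge0$. Balls about the origin are isoperimetric for all volumes if and only if
\begin{equation}\label{eq:stab}
\phi''+(n-1)\frac{1-g'^2+gg''}{g^2}\ge0\qquad\text{for all }r>0 .
\end{equation}
Suppose that this holds and that $A'>0$. Then $B_{r_0}$ is uniquely isoperimetric if \eqref{eq:stab} is strict at $r_0$ or if $\phi'(r_0)>0$.
\end{thm}

\begin{proof}
The function $g^m\phi'$ vanishes at $0$ and is nondecreasing. So $\phi'\ge0$, $A'\ge0$, and the total volume is infinite. The left side of \eqref{eq:stab} is $S/g^2$. Theorem \ref{thm:main} therefore gives everything except uniqueness when $\phi'(r_0)>0$.

In that case let $E=E^*\ne B_{r_0}$ be isoperimetric with volume $V=|B_{r_0}|$. Put $v(r)=|E\setminus B_r|$, and let $F$ give the area of centered spheres as a function of volume. Applying the isoperimetric inequality to $E\cap B_r$ and $E\setminus B_r$ gives, for almost every large $r$,
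\[
-2v'\ge F(v)+F(V-v)-F(V)\ge c\,v^{(n-1)/n},\qquad c>0 .
\]
So $v$ vanishes for large $r$, and $E$ is bounded. As in Lemma \ref{lem:exist}, $\partial E$ is a compact hypersurface of revolution. It is smooth because the data are smooth.

Lemma \ref{lem:EL} applies to its arc. So does Lemma \ref{lem:space}: by Lemma \ref{lem:main} and the truncation used in Theorem \ref{thm:main}(2), $B_{r_0}$ remains isoperimetric in the spaces $M_{a_\epsilon}$ occurring in its proof. The proof of Lemma \ref{lem:main} then gives a contradiction unless the arc runs into the origin.

This cannot happen during Step 1. At the origin $W$ is bounded and $\mu\to0$. Also $D\to0$, since $D$ is $g$ times a difference of principal curvatures in the smooth metric. Finally $\int\mu h'\,ds\le\int\mu\,dt<\infty$. So $U\exp\int\mu h'$ would tend to $0$, whereas it is positive and nondecreasing. Nor can it happen after $s_2$. There $\sigma$ increases, so $\dot\theta$ is eventually below a negative constant, and $s$ and $t$ stay bounded.
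\end{proof}

\begin{example}\label{ex}
We list some consequences.
\begin{enumerate}
\item For $g=r$ or $g=\sinh r$, condition \eqref{eq:stab} is $\phi''\ge0$, which implies $\Delta\phi\ge0$. This recovers the inequalities of \cite{Ch,Si}. More generally, every smooth radial log-convex density makes centered balls isoperimetric whenever $g'\ge0$ and $g'^2-gg''\le1$.

\item With no density and $g'\ge0$, centered balls are isoperimetric if and only if $g'^2-gg''\le1$. For $n\ge3$ this says that the radial sectional curvature $K=-g''/g$ is at most the tangential one. Since $(g'^2-gg'')'=g^2K'$, it holds whenever $K$ is nonincreasing, for instance on paraboloids of revolution of every dimension. The two-dimensional paraboloid is due to Benjamini and Cao \cite{BC}.

\item For $\Psi_S=\rho^j$ and $\Psi_V=\rho^l$, we have the constants $a=j+n-1$, $\gamma=l+1-j$ and $\mu=nj-(n-1)l$. If $\gamma>0$ and $\mu\ge0$, centered balls are isoperimetric if and only if $(j+n-1)(l+1-j)\le n-1$. This contains the inequality of \cite[Cor.~1.1]{FLZ}. In this range, centered balls remain isoperimetric after both densities are multiplied by $e^{\chi(\rho^\gamma)}$, for any nondecreasing convex $C^2$ function $\chi$ on $[0,\infty)$.
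\end{enumerate}
\end{example}

\subsection{Stable spheres that are not isoperimetric}

Identity \eqref{eq:U} also detects a fourth-order obstruction to minimality.

\begin{prop}\label{prop:fourth}
Let $L=\Sph^m$, and let $g$ and $\Psi$ be smooth. Suppose that $S=0$ near $t_0$ and that $Q+\frac m{m+2}\mu^2<0$ at $t_0$. Then there are graphs, arbitrarily close to the fiber $t=t_0$, that bound net volume zero with it and have less area.
\end{prop}

\begin{proof}
An axially symmetric graph $t=u(\theta)$ has weighted mean curvature
\[
\mathcal H(u)=g^{-1}\big(\dot\sigma+(m-1)k+a\cos\sigma\big).
\]
The linearization at $u=t_0$ is $g^{-1}(-\Delta_{\Sph^m}-m)$. On axially symmetric functions, its kernel and cokernel are spanned by $\cos\theta$. By the implicit function theorem in $C^{2,1/2}$, there are smooth families $u_\epsilon$, $\lambda_\epsilon$, $c_\epsilon$ such that the graph of $u_\epsilon$ bounds net volume zero with the fiber and
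\[
\mathcal H(u_\epsilon)=\lambda_\epsilon+c_\epsilon\cos\theta,\qquad u_\epsilon=t_0+\epsilon\cos\theta+O(\epsilon^2).
\]
For small $\epsilon>0$ we have $\sigma=\epsilon\sin\theta\,(1+O(\epsilon))$.

Repeat the derivation of \eqref{eq:U} with $\lambda_\epsilon+c_\epsilon\cos\theta$ in place of $\lambda$. The right side gains the term $-c_\epsilon Wg\sin\theta\cos\sigma$. Since $U$ vanishes at both poles, with $\tilde W=W\exp\int\mu h'$ we get
\[
c_\epsilon\int\tilde Wg\sin\theta\cos\sigma\,ds=\int\tilde W\big(Qh\sin\sigma+m\mu^2h^2\cot\sigma\big)ds .
\]
Now $h=\sigma^2/(m+2)+O(\sigma^4)$, so the last parenthesis equals
\[
\frac{\sigma^3}{m+2}\Big(\big(Q+\tfrac m{m+2}\mu^2\big)(t_0)+O(\epsilon)\Big).
\]
Hence $c_\epsilon<0$ for small $\epsilon>0$. The net volume is constant and $\partial_\epsilon u_\epsilon=\cos\theta+O(\epsilon)$. So the derivative of area with respect to $\epsilon$ is
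\[
c_\epsilon\int_{\Sph^m}Ag\cos\theta\;\partial_\epsilon u_\epsilon<0 .\qedhere
\]
\end{proof}

\begin{thm}\label{thm:false}
Let $n\ge2$, $\beta>\frac{n-1}{n+1}$ and $\delta>0$. There are smooth positive radial densities $\Psi_S$ and $\Psi_V$ on $\R^n$, with infinite total volume, for which every sphere about the origin is strictly stable but some ball about the origin is not isoperimetric. They can be chosen so that
\[
A'>0,\qquad\phi'\ge0,\qquad\Delta(\Psi^\beta)\ge0,\qquad\Delta\phi\ge-\delta|\nabla\phi| .
\]
In particular, Conjecture \ref{conj} is false in every dimension $n\geq 2$.
\end{thm}

\begin{proof}
Choose a smooth function $0\le\xi\le1$ with $\xi=1$ for $t\le2$ and $\xi=0$ for $t\ge3$. Choose a smooth nonzero $q\ge0$ supported in $[0,1]$. With $\gamma=(a-\mu)/m$, solve
\[
a_t=\xi\,(a\gamma-m),\qquad\mu_t=-\xi\big((m-1)\gamma\mu+\beta\mu^2\big)+\kappa q,
\]
with $(a,\mu)=(m,0)$ for $t\le0$. For small $\kappa>0$ the solution stays close to $(m,0)$ on $[0,3]$, and it is constant afterward. So $a>0$ and $\gamma>0$. Also $\mu\ge0$, with $\mu>0$ for $t\ge1$. Since
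\[
(m-a)_t=\tfrac{\xi}{m}\big((m+a)(m-a)+a\mu\big),
\]
we have $a\le m$, and hence $a\gamma\le m$.

Define $g$ and $\phi$ by $(\log g)_t=\gamma$ and $\phi_t=\mu$, with $g=e^t$ and $\phi=0$ for $t\le0$. The densities $\Psi_S=A/\rho^{n-1}$ and $\Psi_V=Ag/\rho^n$ are smooth and equal to $1$ on the unit ball. They give infinite total volume. By \eqref{eq:SQ},
\[
S=(1-\xi)(m-a\gamma)\ge0,\qquad Q+\beta\mu^2\ge0 ,
\]
with equality in both for $1<t<2$. As $\beta>m/(m+2)$, Proposition \ref{prop:fourth} shows that the balls with $1<t<2$ are not isoperimetric.

The second inequality says that $\Delta\phi\ge-\beta\phi'^2$, which is $\Delta(\Psi^\beta)\ge0$. For small $\kappa$ we have $\phi'=\mu/g\le\delta/\beta$, so also $\Delta\phi\ge-\delta\phi'$.

Finally, multiply both densities by $e^{\epsilon r^2}$, where $r$ is the distance from the origin in the warped metric. This adds $2\epsilon g^2$ to $S$, so all centered spheres become strictly stable. Since $g'>0$, it increases both $\phi'$ and $\Delta\phi$, so the other inequalities persist. For small $\epsilon$, a fixed competitor from Proposition \ref{prop:fourth} still has less area than the centered ball of the same volume.
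\end{proof}

\begin{rem*}
Two questions remain. We do not know whether $\Delta\phi\ge0$ in Theorem \ref{thm:main} can be relaxed to $\Delta(\Psi^\beta)\ge0$ for some $0<\beta\le\frac{n-1}{n+1}$. We have also not classified the minimizers at neutrally stable fibers when the origin is singular. For power densities this is done in \cite{FLZ}.
\end{rem*}

\end{document}
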